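\documentclass{amsart}

\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{enumitem}
\setlist[enumerate]{label = \roman*.}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\length}{length}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}

\theoremstyle{definition}
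\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Lifting abelian varieties and finite group schemes over ramified bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
    We prove that all polarized abelian varieties over the residue field of a henselian local ring $R$ lift to $R$ if and only if the residue characteristic is a sum of two products of nonunits, and that all finite commutative group schemes lift if and only if it is one such product. In particular, both lift to every ramified henselian discrete valuation ring, whatever the prime, the ramification index, or the residue field.
\end{abstract}
\maketitle

\section{Introduction}\label{section: intro}

Let $R$ be a henselian local ring with maximal ideal $\fm$ and residue field $k$ of characteristic $p>0$. In this paper we determine when every polarized abelian variety over $k$, and when every finite commutative group scheme over $k$, lifts to $R$.

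Some condition on $R$ is needed. By the Tate--Oort classification \cite{TO70}, a lift of $\alpha_p$ gives a factorization of $p$ into two elements of $\fm$, so $\alpha_p$ does not lift to the Witt vectors. By an example of Ogus (see \cite{Nor81}), an inseparable polarization need not lift to the Witt vectors either. On the other hand, lifts to \emph{some} ring of characteristic zero exist, by work of Oort and Mumford for group schemes \cite{OM68} and of Mumford, Norman and Oort for polarized abelian varieties \cite{Mum69, NO80}. These theorems do not allow one to prescribe the ring. We show that the only obstruction to doing so is a factorization of $p$.

\begin{theoremalpha}\label{theorem: abelian}
    Every polarized abelian variety over $k$ lifts to a polarized abelian scheme over $R$ if and only if
    \[ p = x_1y_1 + x_2y_2 \qquad\text{for some } x_1,x_2,y_1,y_2 \in \fm.\]
\end{theoremalpha}

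\begin{theoremalpha}\label{theorem: finite}
    Every finite commutative group scheme over $k$ lifts to a finite locally free commutative group scheme over $R$ if and only if
    \[ p = xy \qquad\text{for some } x,y \in \fm.\]
\end{theoremalpha}

The ring $R$ need not be noetherian and the field $k$ need not be perfect. For instance, if $C$ is a Cohen ring of an arbitrary field $k$, then every abelian variety over $k$ is the special fiber of a projective abelian scheme over $C[\sqrt{p}]$, also when $p=2$.

Over a discrete valuation ring, we can decide the lifting problem for each individual object. Recall that a finite commutative $k$-group scheme killed by $p$ is a \emph{$\mathrm{BT}_1$} if the kernel of its Frobenius equals the image of its Verschiebung.

\begin{definition}
    A finite commutative $k$-group scheme $G$ has \emph{Barsotti--Tate layers} if $p^aG/p^{a+1}G$ is a $\mathrm{BT}_1$ for every $a \geq 0$.
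\end{definition}

\begin{theoremalpha}\label{theorem: dvr}
    Suppose $R$ is a henselian discrete valuation ring of mixed characteristic and absolute ramification index $e$.
    \begin{enumerate}
        \item A finite commutative $k$-group scheme $G$ lifts to $R$ if and only if $e \geq 2$ or $G$ has Barsotti--Tate layers.
        \item A polarized abelian variety $(A,\lambda)$ over $k$ lifts to $R$ if and only if $e \geq 2$ or $\ker(\lambda)$ has Barsotti--Tate layers.
    \end{enumerate}
\end{theoremalpha}

To construct the lifts, we replace a finite group scheme by an isogeny of $p$-divisible groups of which it is the kernel. The two Dieudonn\'e modules and their images under Frobenius are four lattices in one vector space. Although Frobenius has no useful normal form, the four lattices do: they are a direct sum of pieces of rank one and two, and each piece of rank two deforms along the equation $xy=p$. For a polarization, the pieces have rank two and four, and each piece of rank four deforms along $x_1y_1+x_2y_2=p$. This produces Breuil--Kisin modules, which we then realize by $p$-divisible groups.

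\begin{remark}
    The closest earlier work is Norman's \cite{Nor81}, which treats perfect fields. To our knowledge, lifts of arbitrary polarized abelian varieties to a prescribed ramified base were available from that paper in the range $1<e\leq p-1$, which is empty for $p=2$. Likewise, the classification of finite flat group schemes by Honda systems \cite{Fon75, Con99} addresses the lifting problem for $k$ perfect and $e \leq p-1$, and for $p$ odd and $k$ perfect the case $e=1$ of Theorem \ref{theorem: dvr}.i can be read off from it. The lifting of separable polarizations is due to Grothendieck; see \cite{Oor71}. Our proofs use none of these lifting theorems.
\end{remark}

\begin{remark}
    Beyond discrete valuation rings, the condition $p \in \fm^2$ is not enough. In the regular ring $C[[x_1,y_1,\ldots,x_n,y_n]]/(p - \sum x_iy_i)$, the initial form of $p$ is a nondegenerate quadratic form in $2n$ variables, so $p$ is not a sum of fewer than $n$ products of nonunits. Thus for $n=2$ every polarized abelian variety lifts to this ring while $\alpha_p$ does not, and for $n=3$ some polarized abelian variety does not lift. The equations for $n=1$ and $n=2$ are the familiar singularities of the modular curve $X_0(p)$ and of the paramodular Siegel threefold \cite{Yu11}.
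\end{remark}

In \S\ref{section: BK}, we show that deforming the Breuil--Kisin module of a $p$-divisible group deforms the group. This is known for perfect residue fields, and we deduce the general case. In \S\ref{section: lattices}, we find the normal forms for lattices. The lifts are constructed in \S\ref{section: lifts}, and \S\ref{section: obstructions} shows that the conditions in the three theorems are necessary.

\subsection*{Conventions}

All group schemes are commutative. We fix a Cohen ring $C$ of $k$ and a lift $\varphi: C \to C$ of Frobenius. The $p$-adic completion of $\varinjlim_\varphi C$ is $C' = W(k')$, where $k'$ is the perfect closure of $k$, and $C \to C'$ is faithfully flat and commutes with $\varphi$. We write $\val$ for the valuation on $C[1/p]$ with $\val(p)=1$. A superscript $\vee$ denotes the Cartier dual or the dual abelian scheme.

\section{Breuil--Kisin modules and deformations}\label{section: BK}

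Over an imperfect field, a $p$-divisible group is not determined by a module with Frobenius, since one also needs a connection. We will see that the connection plays no role once the special fiber is fixed.

\subsection{Breuil--Kisin modules}

\begin{definition}
    An \emph{augmented prism} is a $p$-torsion-free complete noetherian local $C$-algebra $B = C \oplus J$, where $J$ is an ideal, together with a Frobenius lift $\varphi$ extending that of $C$ with $\varphi(J) \subseteq J^2$, and a nonzerodivisor $E \in p + J$. It is \emph{finite} if $J$ is nilpotent. Morphisms are $C$-algebra maps respecting $J$, $\varphi$ and $E$.
\end{definition}

The pair $(B,(E))$ is a bounded prism. If $B$ is finite, then $B$ is a finite free $C$-module, every element of $p+J$ is a nonzerodivisor, and $B/E$ is artinian with residue field $k$.

\begin{example}\label{example: prisms}
    Let $\fS = C[[t_1,\ldots,t_d]]$, $J = (t_1,\ldots,t_d)$, $\varphi(t_i) = t_i^p$, and $E = p - f$ with $f \in J$. Then $\fS$ is an augmented prism and $S = \fS/E$ is a complete regular local ring with maximal ideal $JS$. The quotients $\fS_n = \fS/J^n$ are finite augmented prisms, and we write $S_n = \fS_n/E$.

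    If $I$ is a finite free $C$-module, then $C \oplus I$ is a finite augmented prism with $I^2=0$, $\varphi(I)=0$ and $E=p$.
\end{example}

A \emph{Breuil--Kisin module} over $B$ is a finite free $B$-module $\fM$ with a linear map $\Phi: \varphi^*\fM \to \fM$ whose cokernel is a free $B/E$-module. In suitable bases $\Phi = \diag(1,\ldots,1,E,\ldots,E)$. Hence $\Psi = E\Phi^{-1}$ is an injection $\fM \to \varphi^*\fM$, and
\[ \Fil\fM := \Psi(\fM)/E\varphi^*\fM \]
is a direct summand of $\varphi^*\fM/E$.

Fix a Breuil--Kisin module $M$ over $C$, where $E=p$. A \emph{deformation} of $M$ over $B$ is a Breuil--Kisin module $\fM$ with an isomorphism $\fM/J\fM \cong M$. Let $\Def_M(B)$ be the set of isomorphism classes, and put
\[ T_M = \Hom_k\bigl(\Fil M, (\varphi^*M/p)/\Fil M\bigr).\]
The next lemma is a version of the usual description of lifts of windows by lifts of the Hodge filtration; compare \cite{Lau10, Ito25}.

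\begin{lemma}\label{lemma: hodge lifts}
    Deformations of $M$ over a finite augmented prism have no nontrivial automorphisms. Let $B \to B'$ be a surjection of finite augmented prisms whose kernel $I$ satisfies $JI = 0$ and $\varphi(I)=0$. Then each fiber of $\Def_M(B) \to \Def_M(B')$ is a torsor under $T_M \otimes_k I/pI$, functorially in $B \to B'$.
\end{lemma}
\begin{proof}
    An endomorphism $u$ of $\fM$ satisfies $Eu = \Phi \circ \varphi^*(u) \circ \Psi$. Suppose $u \equiv 0 \bmod J$. Since $\varphi^n(J) = 0$ for large $n$, iterating gives $E\varphi(E) \cdots \varphi^{n-1}(E)u=0$, so $u=0$. This proves the first claim.

    Let $\fM'$ be a deformation over $B'$. The Frobenius of $B$ factors through a map $B' \to B$; let $P$ be the base change of $\fM'$ along this map. For any lift $\fM$ of $\fM'$ we have $\varphi^*\fM = P$, and $\Psi$ identifies $\fM$ with the preimage of $\Fil\fM \subseteq P/E$. Conversely, take a direct summand of $P/E$ lifting $\Fil\fM'$, and let $\fM$ be its preimage in $P$. Choosing a basis of $P$ adapted to the summand shows that $\fM$ is free and that $\fM \otimes_B B' = \Psi(\fM') \cong \fM'$. Thus $\varphi^*\fM = P$, and multiplication by $E$ defines $\Phi: P \to \fM$. These constructions are mutually inverse. The kernel of $B/E \to B'/E$ is $I/EI = I/pI$, so the lifts of the summand form a torsor under $T_M \otimes_k I/pI$.
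\end{proof}

\subsection{The module of a $p$-divisible group}

We state the results we need from prismatic Dieudonn\'e theory. For a $p$-divisible group $X$, we write $M(X)$ for the contravariant prismatic Dieudonn\'e crystal of $X^\vee$, so that $M$ is covariant.

\begin{theorem}[Ansch\"utz--Le Bras, \cite{ALB23}, \S\S4.3, 4.6, 5.2]\label{theorem: ALB}
    Let $U$ be a complete regular local ring of residue characteristic $p$, possibly a field.
    \begin{enumerate}
        \item A $p$-divisible group $X$ over $U$ and a map $U \to B/E$ determine a Breuil--Kisin module $M_B(X)$, functorially in $X$ and compatibly with base change in $U$ and $B$. Its rank is the height of $X$, and $\Fil M_B(X)$ has rank $\dim X^\vee$.
        \item There is a natural perfect pairing $M_B(X) \times M_B(X^\vee) \to L_B := M_B(\mathbb{Q}_p/\Z_p)$ compatible with $\Phi$. The module $L_B$ has rank one and $\Phi(\varphi^*L_B) = EL_B$.
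        \item If $k$ is perfect, then $M_\fS$ is an equivalence from $p$-divisible groups over $S$ to Breuil--Kisin modules over $\fS$. For $X$ over $k$, the module $\varphi^*M_C(X)$ is the classical contravariant Dieudonn\'e module of $X^\vee$.
    \end{enumerate}
\end{theorem}

An equivalence as in iii.\ was first obtained for all $p$ by Lau \cite{Lau14}. The pairing in ii.\ is induced by the Cartier pairing, as in crystalline Dieudonn\'e theory \cite[Chapitre 5]{BBM82}. Since the Weil pairing of a polarization is antisymmetric, so is the form that a polarization induces on $M_C(A[p^\infty])$. As $C$ is torsion-free, this form is alternating, even for $p=2$.

\subsection{Imperfect residue fields}

Let $X$ be a $p$-divisible group over $k$ and $M = M_C(X)$. Deformations of $X$ are unobstructed, have no automorphisms, and have tangent space $T_X = \Lie X \otimes_k \Lie X^\vee$ \cite[\S4]{Ill85}. Hence the deformation functor on artinian local $C$-algebras with residue field $k$ is pro-represented by a power series ring $U$ over $C$, and $U \widehat{\otimes}_C C'$ plays the same role for $X_{k'}$. Applying Theorem \ref{theorem: ALB} to the universal deformation gives a natural map
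\[ \theta_B: \Def_X(B/E) \to \Def_M(B)\]
for finite augmented prisms $B$.

For $B = C \oplus I$, both sides have a base point given by the constant deformation, and $\theta_B$ becomes a map $T_X \otimes_k I/pI \to T_M \otimes_k I/pI$. It is natural in the finite free $C$-module $I$, so it is $\kappa \otimes 1$ for a $k$-linear map $\kappa: T_X \to T_M$.

\begin{lemma}\label{lemma: equivariance}
    Let $B \to B'$ and $I$ be as in Lemma \ref{lemma: hodge lifts}. For $z \in \Def_X(B/E)$ and $\delta \in T_X \otimes_k I/pI$, we have $\theta_B(z+\delta) = \theta_B(z) + (\kappa \otimes 1)(\delta)$.
\end{lemma}
\begin{proof}
    Let $\tilde B = B \times_C (C \oplus I) = B \oplus I$. There are morphisms of augmented prisms
    \[ i: B \to \tilde B, \qquad \mathrm{pr}, \mathrm{add}: \tilde B \to B, \qquad q: \tilde B \to C \oplus I,\]
    where $i$ is the inclusion, $\mathrm{pr}$ and $q$ are the projections, and $\mathrm{add}(b,n) = b+n$. Since $\tilde B/E = B/E \times_k (k \oplus I/pI)$, there is a unique $\tilde z \in \Def_X(\tilde B/E)$ with $\mathrm{pr}(\tilde z) = z$ and $q(\tilde z) = \delta$, and by definition $z+\delta = \mathrm{add}(\tilde z)$. Both $\theta(\tilde z)$ and $i\theta(z)$ lift $\theta(z)$ along $\mathrm{pr}$, so $\theta(\tilde z) = i\theta(z) + \eta$ for some $\eta \in T_M \otimes_k I/pI$. Applying $q$ gives $\eta = (\kappa \otimes 1)(\delta)$, and applying $\mathrm{add}$ gives $\theta(z+\delta) = \theta(z) + \eta$.
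\end{proof}

\begin{theorem}\label{theorem: realization}
    Let $\fS$ and $S$ be as in Example \ref{example: prisms}, with $d \geq 1$ and $k$ arbitrary.
    \begin{enumerate}
        \item Every deformation of $M_C(X)$ over $\fS$ is isomorphic to $M_\fS(\cX)$ for a lift $\cX$ of $X$ to $S$.
        \item Let $h: X_1 \to X_0$ be an isogeny over $k$ and let $\cX_i$ lift $X_i$ to $S$. If $M_C(h)$ lifts to a morphism $M_\fS(\cX_1) \to M_\fS(\cX_0)$, then $h$ lifts to an isogeny $\cX_1 \to \cX_0$.
    \end{enumerate}
\end{theorem}
\begin{proof}
    We first show that $\kappa$ is bijective. Its formation commutes with $C \to C'$, so we may assume $k$ is perfect. A deformation of $M$ over $\fS_2$ lifts to $\fS$, as one sees by writing $\Phi$ as a product of invertible matrices and $\diag(1,\ldots,E)$. By Theorem \ref{theorem: ALB}.iii, applied to $\fS$ and to $C$, this lift comes from a lift of $X$ to $S$. Thus $\theta_{\fS_2}$ is surjective. By Lemma \ref{lemma: equivariance} for $\fS_2 \to C$, the map $\kappa$ is surjective. Its source and target both have dimension $\dim X \cdot \dim X^\vee$, so it is bijective.

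    Now let $k$ be arbitrary. Lemmas \ref{lemma: hodge lifts} and \ref{lemma: equivariance} apply to $\fS_{n+1} \to \fS_n$ for $n \geq 1$, so by induction every $\theta_{\fS_n}$ is bijective. A deformation $\fM$ over $\fS$ therefore determines compatible maps $U \to S_n$, hence a map $U \to S$ and a lift $\cX$. The isomorphisms $M_\fS(\cX)/J^n \cong \fM/J^n$ are unique, so they are compatible. This proves i.

    For ii., $h$ lifts uniquely to a quasi-isogeny over $S_n$, and the locus where this is an isogeny is a closed subscheme of $\Spec S_n$ \cite[Proposition 2.9]{RZ96}. By Theorem \ref{theorem: ALB}.iii for $C'[[t_1,\ldots,t_d]]$, the ideal of this subscheme vanishes in $S_n \otimes_C C'$. It is therefore zero by faithful flatness. The resulting isogenies over the $S_n$ are compatible and define an isogeny over $S$.
\end{proof}

\section{Normal forms for lattices}\label{section: lattices}

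\subsection{Adapted bases}

Let $\mathcal V$ be a finite-dimensional vector space over $C[1/p]$. A \emph{lattice pair} in $\mathcal V$ is a pair of $C$-lattices $(M,N)$ with $pM \subseteq N \subseteq M$. A basis of $\mathcal V$ is \emph{adapted} to $(M,N)$ if both $M$ and $N$ are spanned by multiples of the basis vectors. Adapted bases exist: lift a basis of $M/pM$ extending one of $N/pM$.

To a lattice pair we attach the function $\nu$ on $\mathcal V$ which equals $n$ on $p^nM \setminus p^nN$, equals $n + \frac12$ on $p^nN \setminus p^{n+1}M$, and is $\infty$ at zero. A basis $(e_i)$ is adapted if and only if
\begin{equation}\label{eq: orthogonal}
    \nu\Bigl(\sum c_ie_i\Bigr) = \min_i\, \bigl(\val(c_i) + \nu(e_i)\bigr).
\end{equation}
If an idempotent $\pi$ satisfies $\nu(\pi v) \geq \nu(v)$ for all $v$, then it preserves $M$ and $N$, so it decomposes the pair.

Part i.\ of the next lemma is a case of the simultaneous diagonalization of two norms \cite{GI63}, and ii.\ is its analogue for alternating forms. We include the proofs.

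\begin{lemma}\label{lemma: adapted}
    \begin{enumerate}
        \item Any two lattice pairs in $\mathcal V$ have a common adapted basis.
        \item If $\psi$ is a nondegenerate alternating form on $\mathcal V$, then any lattice pair has an adapted basis $e_1,f_1,\ldots,e_g,f_g$ such that the planes spanned by $e_i,f_i$ are mutually orthogonal.
    \end{enumerate}
\end{lemma}
\begin{proof}
    For i., let $\nu_0,\nu_1$ be the two functions. In a basis adapted to the first pair, choose a vector $e$ minimizing $\nu_1 - \nu_0$. By \eqref{eq: orthogonal}, $\nu_1(v) - \nu_1(e) \geq \nu_0(v) - \nu_0(e)$ for all $v$. Expand $e$ in a basis adapted to the second pair and take a coordinate at which the minimum in \eqref{eq: orthogonal} is attained. After rescaling, this is a linear form $\ell$ with $\ell(e)=1$ and $\val \ell(v) \geq \nu_1(v) - \nu_1(e)$. The idempotent $v \mapsto \ell(v)e$ then decreases neither $\nu_1$ nor $\nu_0$. We conclude by induction applied to its kernel.

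    For ii., choose vectors $e,f$ in an adapted basis minimizing $\val\psi(e,f) - \nu(e) - \nu(f)$. By \eqref{eq: orthogonal}, they minimize this quantity among all pairs of nonzero vectors. Hence the orthogonal idempotents
    \[ v \mapsto \frac{\psi(v,f)}{\psi(e,f)}e, \qquad v \mapsto \frac{\psi(e,v)}{\psi(e,f)}f\]
    do not decrease $\nu$. The intersection of their kernels is the $\psi$-orthogonal complement of $e$ and $f$, to which we apply induction.
\end{proof}

\begin{lemma}\label{lemma: matching}
    Let $a_1,\ldots,a_n \in \Z$ and $d_1,\ldots,d_n \in \{-1,0,1\}$. Suppose that $(a_i+d_i)_i$ is a permutation of $(a_i)_i$. Then for each $a$, there are as many $i$ with $(a_i,d_i) = (a,1)$ as with $(a_i,d_i) = (a+1,-1)$.
\end{lemma}
\begin{proof}
    The difference of these two numbers is $\#\{i \mid a_i \leq a\} - \#\{i \mid a_i+d_i \leq a\}$.
\end{proof}

\subsection{Isogenies and polarizations}

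If $M$ is a Breuil--Kisin module over $C$ and $N = \Phi(\varphi^*M)$, then $(M,N)$ is a lattice pair. The decompositions below respect these lattices, but in general they do not respect $\Phi$.

\begin{proposition}\label{prop: isogeny normal form}
    Let $h: X_1 \to X_0$ be an isogeny of $p$-divisible groups over $k$. Put $M_i = M_C(X_i)$ and $N_i = \Phi(\varphi^*M_i)$, and regard $M_1$ as a sublattice of $M_0$. Then $(M_0,N_0,M_1,N_1)$ is a direct sum of quadruples of the following two kinds, where $a \geq 0$:
    \begin{enumerate}
        \item \emph{lines}: $M_0$ has rank one, $M_1 = p^aM_0$, and $N_i = p^\alpha M_i$ for $i=0,1$, with $\alpha \in \{0,1\}$;
        \item \emph{planes}: $M_0 = \langle e,e'\rangle$, $N_0 = \langle e,pe' \rangle$, $M_1 = p^aN_0$, and $N_1 = p^{a+1}M_0$.
    \end{enumerate}
    There are no planes if and only if $\ker(h)$ has Barsotti--Tate layers.
\end{proposition}
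\begin{proof}
    By Lemma \ref{lemma: adapted}, there is a basis $(e_i)$ of $M_0$ such that
    \[ N_0 = \langle p^{\alpha_i}e_i \rangle, \qquad M_1 = \langle p^{a_i}e_i \rangle, \qquad N_1 = \langle p^{a_i+\beta_i}e_i\rangle, \qquad \alpha_i,\beta_i \in \{0,1\}.\]
    The map $\Phi$ identifies $\varphi^*M_1 \subseteq \varphi^*M_0$ with $N_1 \subseteq N_0$. Hence $N_1 \subseteq N_0$ and $M_1 \subseteq M_0$ have the same elementary divisors, and Lemma \ref{lemma: matching} applies with $d_i = \beta_i - \alpha_i$. The vectors with $d_i=0$ give lines. The others can be matched in pairs $e,e'$, where $(a_i,\alpha_i,\beta_i)$ is $(a,0,1)$ for $e$ and $(a+1,1,0)$ for $e'$. Each such pair gives a plane.

    For the last claim we may extend scalars to $C'$. By Theorem \ref{theorem: ALB}.iii, the module $D_j = (p^jM_0+M_1)/(p^{j+1}M_0+M_1)$ is a Frobenius twist of the covariant Dieudonn\'e module of $p^jG/p^{j+1}G$, where $G = \ker(h)$. This group is a $\mathrm{BT}_1$ if and only if the ranks of $\Phi$ and $\Psi$ on $D_j$ add up to $\dim D_j$. Use $\Phi$ to identify $\varphi^*D_j$ with $D_j' = (p^jN_0+N_1)/(p^{j+1}N_0+N_1)$. Then $\Phi: D_j' \to D_j$ is induced by the inclusion and $\Psi: D_j \to D_j'$ by multiplication by $p$, so both ranks can be computed summand by summand.

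    For a line and $j<a$, the space $D_j$ has dimension one and exactly one of the two maps is nonzero. For a plane and $j<a$, it has dimension two and both maps have rank one. For a plane and $j=a$, it has dimension one and both maps vanish. In all other cases $D_j=0$. The claim follows.
\end{proof}

Let $(A,\lambda)$ be a polarized abelian variety over $k$. Put $X = A[p^\infty]$, $M = M_C(X)$ and $N = \Phi(\varphi^*M)$. After choosing a basis of $L_C$, the polarization defines an alternating form $\psi: M \times M \to C$ which is nondegenerate over $C[1/p]$ and satisfies
\begin{equation}\label{eq: similitude}
    \psi(\Phi(1 \otimes v), \Phi(1 \otimes w)) = pc\,\varphi(\psi(v,w))
\end{equation}
for a fixed unit $c \in C$. Let $\Omega = \left(\begin{smallmatrix} 0 & 1 \\ -1 & 0\end{smallmatrix}\right)$.

\begin{proposition}\label{prop: polarization normal form}
    The triple $(M,N,\psi)$ is an orthogonal direct sum of triples of the following two kinds, where $a \geq 0$:
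    \begin{enumerate}
        \item $M = \langle e,f \rangle$ with Gram matrix $p^a\Omega$, and $N = \langle e,pf \rangle$;
        \item $M = \langle e,f,e',f' \rangle$ with Gram matrix $p^a\diag(\Omega,p\Omega)$, and $N = \langle pe,pf,e',f' \rangle$.
    \end{enumerate}
    If $\ker(\lambda)$ has Barsotti--Tate layers, then only the first kind occurs.
\end{proposition}
\begin{proof}
    Take a basis as in Lemma \ref{lemma: adapted}.ii, rescaled so that it is a basis of $M$ and $\psi(e_i,f_i) = p^{a_i}$. Let $1+d_i$ be the number of vectors among $e_i,f_i$ which are not in $N$. On the corresponding summand of $N$, the form $\psi$ has Gram matrix $p^{a_i+d_i+1}\Omega$. By \eqref{eq: similitude}, the elementary divisors of $\psi$ on $N$ are $p$ times those on $M$, so Lemma \ref{lemma: matching} applies. The indices with $d_i=0$ give summands of the first kind, after replacing $(e_i,f_i)$ by $(f_i,-e_i)$ if necessary. The remaining indices are matched in pairs $(a,1)$, $(a+1,-1)$, which give summands of the second kind.

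    Write $\#$ for the dual lattice with respect to $\psi$. By Theorem \ref{theorem: ALB}.ii, the quadruple attached to $\lambda: X \to X^\vee$ is $(M^\#, pN^\#, M, N)$, and our basis is adapted to both of its pairs. In a summand of the second kind, these four lattices meet the line through $e$ in the spans of $p^{-a}e$, $p^{-a}e$, $e$ and $pe$. This vector therefore belongs to a plane in the proof of Proposition \ref{prop: isogeny normal form}, so $\ker(\lambda)$ does not have Barsotti--Tate layers.
\end{proof}

\section{Construction of lifts}\label{section: lifts}

Let $\fS$, $E = p-f$ and $S$ be as in Example \ref{example: prisms}. We deform a Breuil--Kisin module by composing its Frobenius with a matrix, in the manner of Norman's description of deformations of Cartier modules \cite{Nor75}.

Let $M$ be a Breuil--Kisin module over $C$ and $N = \Phi(\varphi^*M)$. A \emph{modification} of $M$ is an $\fS$-linear map
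\[ g: N \otimes_C \fS \to M \otimes_C \fS\]
which reduces to the inclusion modulo $J$ and whose cokernel is a free $S$-module. It defines a deformation $M^g = (M \otimes_C \fS,\, g \circ (\Phi \otimes 1))$ of $M$. Being a modification depends only on the pair $(M,N)$, so modifications can be defined one summand at a time.

\subsection{Isogenies}

\begin{proposition}\label{prop: lift isogeny}
    Let $h: X_1 \to X_0$ be an isogeny of $p$-divisible groups over $k$. Suppose that $f = xy$ with $x,y \in J$, or that $\ker(h)$ has Barsotti--Tate layers. Then $h$ lifts to an isogeny of $p$-divisible groups over $S$.
\end{proposition}
\begin{proof}
    Decompose $(M_0,N_0,M_1,N_1)$ as in Proposition \ref{prop: isogeny normal form}. On a line, let $g$ be multiplication by $(E/p)^\alpha$. If planes occur, then $f=xy$, and on a plane we set
    \[ g(e) = e + xe', \qquad g(pe') = ye + pe'.\]
    Then $g(pe) = pe + x(pe')$, so $g$ carries $pM_0 \otimes \fS$ into $N_0 \otimes \fS$. Multiplying by $p^a$, it carries $N_1 \otimes \fS$ into $M_1 \otimes \fS$. In the evident bases, the maps $N_0 \otimes \fS \to M_0 \otimes \fS$ and $N_1 \otimes \fS \to M_1 \otimes \fS$ have matrices
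    \[ \begin{pmatrix} 1 & y \\ x & p \end{pmatrix} \qquad\text{and}\qquad \begin{pmatrix} p & y \\ x & 1 \end{pmatrix}.\]
    Each has a unit entry and determinant $E$, so each has cokernel $S$.

    Thus $g$ is a modification of both $M_0$ and $M_1$, and the inclusion $M_1^g \to M_0^g$ is a morphism of Breuil--Kisin modules lifting $M_C(h)$. Now apply Theorem \ref{theorem: realization}.
\end{proof}

\begin{proposition}\label{prop: lift finite}
    Let $G$ be a finite $k$-group scheme. Suppose that $f = xy$ with $x,y \in J$, or that $G$ has Barsotti--Tate layers. Then $G$ lifts to $S$.
\end{proposition}
\begin{proof}
    The prime-to-$p$ part of $G$ is \'etale and lifts, so assume $G$ has $p$-power order. By Raynaud's theorem \cite[Th\'eor\`eme 3.1.1]{BBM82}, a finite locally free group scheme over a local ring embeds in an abelian scheme. An embedding $G \subseteq A$ presents $G$ as the kernel of $A[p^\infty] \to (A/G)[p^\infty]$. Lift this isogeny by Proposition \ref{prop: lift isogeny} and take the kernel.
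\end{proof}

\subsection{Polarizations}

\begin{proposition}\label{prop: lift polarization}
    Let $(A,\lambda)$ be a polarized abelian variety over $k$. Suppose that $f = x_1y_1+x_2y_2$ with $x_i,y_i \in J$, or that $\ker(\lambda)$ has Barsotti--Tate layers. Then $(A,\lambda)$ lifts to $S$.
\end{proposition}
\begin{proof}
    Choose a basis $\ell$ of $L_\fS$ and use its reduction to define $\psi$. Then $\Phi(1 \otimes \ell) = Ecu\,\ell$, where $c$ is the unit in \eqref{eq: similitude} and $u \in 1+J$. Extend $\psi$ bilinearly to $M \otimes_C \fS$. We first construct a modification $g_0$ with
    \begin{equation}\label{eq: multiplier}
        \psi(g_0v,g_0w) = (E/p)\,\psi(v,w) \qquad\text{for all } v,w \in N.
    \end{equation}

    Decompose $(M,N,\psi)$ as in Proposition \ref{prop: polarization normal form}. On a summand of the first kind, set $g_0(e) = e$ and $g_0(pf) = Ef$. If the second kind occurs, then $E = p - x_1y_1 - x_2y_2$. Put
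    \[ Z = \begin{pmatrix} x_1 & x_2 \\ y_2 & -y_1 \end{pmatrix},\]
    so that $E = p + \det Z$, and let $Z^*$ be the adjugate of $Z$. With respect to the bases $pe,pf,e',f'$ of $N$ and $e,f,e',f'$ of $M$, set
    \[ g_0 = \begin{pmatrix} p & Z \\ -Z^* & 1 \end{pmatrix}.\]
    Eliminating the identity block leaves $p + ZZ^* = E$, so the cokernel is $S^2$. The identities $Z^t\Omega Z = (Z^*)^t\Omega Z^* = (\det Z)\Omega$ and $(Z^*)^t\Omega = \Omega Z$ give
    \[ g_0^t \begin{pmatrix} \Omega & 0 \\ 0 & p\Omega \end{pmatrix} g_0 = E\begin{pmatrix} p\Omega & 0 \\ 0 & \Omega \end{pmatrix}.\]
    The Gram matrix of our basis of $N$ is $p^a\diag(p^2\Omega,p\Omega)$, so \eqref{eq: multiplier} holds.

    The lattice $N$ is an orthogonal sum of rank two lattices with chosen bases. Let $g$ be $g_0$ precomposed with the automorphism of $N \otimes \fS$ which multiplies the second vector of each of these bases by $u$. Then $g$ is a modification, and it multiplies $\psi$ by $uE/p$. By \eqref{eq: similitude},
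    \[ \psi(g\Phi(1 \otimes v), g\Phi(1 \otimes w)) = Ecu\,\varphi(\psi(v,w)),\]
    that is, $\psi\cdot\ell: M^g \times M^g \to L_\fS$ is compatible with Frobenius.

    By Theorem \ref{theorem: realization}.i, $M^g = M_\fS(\cX)$ for a lift $\cX$ of $A[p^\infty]$. By Theorem \ref{theorem: ALB}.ii, the pairing defines a morphism $M_\fS(\cX) \to M_\fS(\cX^\vee)$ lifting $M_C(\lambda)$. By Theorem \ref{theorem: realization}.ii, $\lambda[p^\infty]$ lifts to $\cX \to \cX^\vee$.

    The Serre--Tate theorem \cite[Theorem 1.2.1]{Kat81} now gives a formal abelian scheme $\cA$ over $S$ lifting $A$ and a homomorphism $\tilde\lambda: \cA \to \cA^\vee$ lifting $\lambda$. It is symmetric by rigidity. The pullback of the Poincar\'e bundle along $(1,\tilde\lambda)$ is ample on the special fiber, so $\cA$ and $\tilde\lambda$ algebraize by Grothendieck's existence theorem. That pullback is then ample on all fibers, so $\tilde\lambda$ is a polarization.
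\end{proof}

\subsection{Henselian bases}

\begin{theorem}\label{theorem: sufficiency}
    Let $R$ be a henselian local ring with residue field $k$.
    \begin{enumerate}
        \item A finite $k$-group scheme lifts to $R$ if it has Barsotti--Tate layers or if $p = xy$ with $x,y \in \fm$.
        \item A polarized abelian variety $(A,\lambda)$ over $k$ lifts to $R$ if $\ker(\lambda)$ has Barsotti--Tate layers or if $p = x_1y_1+x_2y_2$ with $x_i,y_i \in \fm$.
    \end{enumerate}
\end{theorem}
\begin{proof}
    According to the case, let $f$ be the polynomial $t_1$, $t_1t_2$ or $t_1t_2+t_3t_4$. The equation $f = p$ then has a solution in $\fm$.

    The object to be lifted descends to a finitely generated subfield $k_0 \subseteq k$, and the condition on layers is insensitive to field extension. Write $k_0$ as a finite separable extension of $\Fp(T_1,\ldots,T_m)$. Let $O$ be the finite \'etale local algebra over $\Z[T_1,\ldots,T_m]_{(p)}$ with residue field $k_0$. Lifting the $T_i$ to $R$ and applying Hensel's lemma gives a local homomorphism $O \to R$. Let $S^h$ be the henselization of $O[t]/(p-f)$ at the maximal ideal generated by the $t_i$. The solution of $f=p$ extends $O \to R$ to a local homomorphism $S^h \to R$, so it suffices to lift to $S^h$.

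    The completion of $O$ is a Cohen ring of $k_0$, so the completion $S$ of $S^h$ is of the form in Example \ref{example: prisms}. By Propositions \ref{prop: lift finite} and \ref{prop: lift polarization}, there is a lift over $S$. Since $S^h$ is excellent, $S$ is a filtered colimit of smooth $S^h$-algebras by Popescu's theorem \cite[Tag 07GC]{stacks-project}. The lift descends to one of them, say $Q$. As $S^h$ is henselian, the point $Q \to S \to k_0$ extends to an $S^h$-algebra map $Q \to S^h$. Base change along this map gives a lift over $S^h$.
\end{proof}

\section{Obstructions to lifting}\label{section: obstructions}

\subsection{Factorizations of $p$}

\begin{lemma}\label{lemma: factorization}
    Let $h: \cA \to \mathcal B$ be an isogeny of abelian schemes over a local ring $R$ whose kernel is killed by $p$. Suppose that the special fiber $G$ of the kernel has order $p^r>1$ and is killed by Frobenius and Verschiebung. Then $p$ is a sum of $r$ products of two elements of $\fm$.
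\end{lemma}
\begin{proof}
    There is an isogeny $h'$ with $h'h = p$. On the special fiber $A$, the Verschiebung $V: A^{(p)} \to A$ kills $G^{(p)}$, so $V = \mu \circ h_k^{(p)}$ for some $\mu$. Since $FV=p$, we get $(h_k')^{(p)} = F \circ \mu$. Thus $\Lie(h')$ vanishes modulo $\fm$.

    The kernel of $\Lie(h_k)$ is $\Lie G$, which has dimension $r$ because $G$ is killed by Frobenius. Hence in suitable bases $\Lie(h) = \diag(1,\ldots,1,P)$, where $P$ is an $r \times r$ matrix with entries in $\fm$. The last diagonal entry of $\Lie(h')\Lie(h) = p$ is the required expression.
\end{proof}

\begin{example}\label{example: threefold}
    We construct a polarized abelian threefold over $\Fp$ to which the lemma applies with $r=2$. Let $Y$ be an elliptic curve over $\Fp$ whose Frobenius $\pi$ satisfies $\pi^2=-p$; one exists for every $p$ \cite[Theorem 4.1]{Wat69}. Its Verschiebung is $\bar\pi = -\pi$. Choose integers $a,b$ with $1+a^2+b^2 \equiv 0 \bmod p$, and consider the isogeny
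    \[ \beta = \begin{pmatrix} \pi & -a & -b \\ 0 & 1 & 0 \\ 0 & 0 & 1 \end{pmatrix}: Y^3 \to Y^3\]
    of degree $p$. Pulling back the product polarization gives a polarization $\lambda = \bar\beta^t\beta$ of degree $p^2$, and
    \[ \lambda^{-1} = \begin{pmatrix} (1+a^2+b^2)/p & a/\pi & b/\pi \\ -a/\pi & 1 & 0 \\ -b/\pi & 0 & 1 \end{pmatrix}.\]
    Since $\pi\lambda^{-1}$ has entries in $\Z[\pi]$, both Frobenius and Verschiebung kill $\ker(\lambda)$.
\end{example}

\begin{proof}[Proof of Theorems \ref{theorem: abelian} and \ref{theorem: finite}]
    The conditions are sufficient by Theorem \ref{theorem: sufficiency}.

    Suppose $\alpha_p$ lifts to $R$. The lift is killed by $p$ by Deligne's theorem \cite[\S1]{TO70}, and it is the kernel of an isogeny of abelian schemes by Raynaud's theorem. Lemma \ref{lemma: factorization} gives $p=xy$.

    Suppose the base change to $k$ of Example \ref{example: threefold} lifts to $(\cA,\tilde\lambda)$. By Lemma \ref{lemma: factorization}, it suffices to show that $p$ kills $K = \ker(\tilde\lambda)$. After a faithfully flat base change, $\tilde\lambda$ is defined by a relatively ample line bundle $\mathcal L$, whose direct image is locally free of rank $\sqrt{\deg\lambda} = p$. The theta group of $\mathcal L$ is a central extension of $K$ by $\mathbb G_m$, and it acts on this direct image with $\mathbb G_m$ acting by scalars. Commutators have determinant one, so the commutator pairing $K \times K \to \mathbb G_m$ is killed by $p$. This pairing is perfect on fibers \cite[\S23]{Mum70}, hence perfect. Therefore $p$ kills $K$.
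\end{proof}

\subsection{Unramified bases}

The following proof uses a length count of the kind found in Fontaine--Laffaille theory \cite{FL82}. It does not use any classification over the Witt vectors, so it is valid for $p=2$.

\begin{proposition}\label{prop: unramified}
    If a finite $k$-group scheme $G$ lifts to a discrete valuation ring with uniformizer $p$, then $G$ has Barsotti--Tate layers.
\end{proposition}
\begin{proof}
    After base change, we may assume that $k$ is perfect, that the ring is $W = W(k)$, and that $G$ has $p$-power order. By Raynaud's theorem, the Cartier dual of the lift is the kernel of an isogeny of $p$-divisible groups over $W$. Let $H_0 \subseteq H_1$ be the contravariant Dieudonn\'e modules of their special fibers, regarded as lattices in an isocrystal $\mathcal V$. Then $H_1/H_0$ is the covariant Dieudonn\'e module of $G$.

    The Hodge filtrations of the two $p$-divisible groups over $W$ are direct summands of the $H_i$ which lift $VH_i/pH_i$ and are compatible with the isogeny \cite[\S\S3.3, 4.3]{BBM82}. They have the same rank, so they span the same subspace $\Lambda \subseteq \mathcal V$. Thus $H_0$ and $H_1$ satisfy
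    \begin{equation}\label{eq: divisible}
        VH = (\Lambda \cap H) + pH.
    \end{equation}
    This property passes to sums of lattices. Indeed, the inclusion $\subseteq$ is clear for a sum, and the colength in $H$ of either side of \eqref{eq: divisible} does not depend on the lattice $H$. In particular, \eqref{eq: divisible} holds for $H = p^aH_1 + H_0$ and for $H' = p^{a+1}H_1+H_0$.

    We compute the ranks of $V$ and $F$ on $H/H'$, noting that $pH \subseteq H'$. The image of $V$ is $((\Lambda \cap H) + H')/H'$, so
    \[ \rank V = \length\, (\Lambda \cap H)/(\Lambda \cap H').\]
    The image of $F$ is $(FH+H')/H'$. Applying the bijection $V$ of $\mathcal V$ turns this into
    \[ \bigl(pH + (\Lambda \cap H')\bigr)\big/\bigl(pH' + (\Lambda \cap H')\bigr).\]
    Both lattices here meet $\Lambda$ in $\Lambda \cap H'$. Hence $\rank F = \length \overline{H}/\overline{H'}$, where a bar denotes the image in $\mathcal V/\Lambda$. The two ranks add up to $\length H/H'$, so $p^aG/p^{a+1}G$ is a $\mathrm{BT}_1$.
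\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: dvr}]
    If $e \geq 2$ and $\varpi$ is a uniformizer, then $p = \varpi \cdot (p/\varpi)$ is a product of two elements of $\fm$. Thus the conditions are sufficient by Theorem \ref{theorem: sufficiency}. If $e=1$, they are necessary by Proposition \ref{prop: unramified}, since a lift of $(A,\lambda)$ gives a lift of $\ker(\lambda)$.
\end{proof}

\end{document}
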